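\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Ex}[thm]{Example}
\newtheorem*{thm*}{Theorem}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\ov}{\overline}
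\newcommand{\til}{\widetilde}

\begin{document}

\title{Zero-cycles on del Pezzo surfaces of degree 1 and 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colliot-Th\'el\`ene and Sansuc conjectured a description of the kernel and the image of the map from zero-cycles of degree $0$ on a rational surface over a number field to zero-cycles over the completions. We prove the description of the kernel for every del Pezzo surface of degree $1$ whose Galois group contains the Bertini involution, and for a similar class of surfaces of degree $2$. We prove the description of the image under an additional local hypothesis. This gives the whole conjecture for infinite families of surfaces of degree $1$ and Picard rank $1$. The results are unconditional. They rest on a theorem which allows one to change the Brauer class by which a sheaf on the surface is twisted.
\end{abstract}

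\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically rational surface over a number field $k$, and let $A_0(X)$ be its Chow group of zero-cycles of degree $0$. If $T$ is the torus with character group $\Pic\ov X$, there is an injective homomorphism $\Phi: A_0(X)\to H^1(k,T)$. In 1981, Colliot-Th\'el\`ene and Sansuc \cite[Conjecture~A]{CTS} conjectured that $\Phi$ and local duality give an exact sequence
\begin{equation}\label{A}\tag{A}
0\to \Sha^1(k,T)\to A_0(X)\to\bigoplus_v A_0(X_{k_v})\to \Hom\big(H^1(k,\Pic\ov X),\bQ/\bZ\big).
\end{equation}
By the Poitou--Tate sequence, this says that a class in $H^1(k,T)$ which comes from a zero-cycle over every completion comes from a zero-cycle over $k$. The difficulty is therefore to construct zero-cycles.

The conjecture was proved for Ch\^atelet surfaces in \cite{CTSSD} and for conic bundles over $\bP^1$ by Salberger \cite{Sa,Sa2}. Salberger's method has since been extended to very general fibrations \cite{CT00,Wi,HW}. It needs a pencil whose members satisfy a local-global principle, and no such pencil is known on a del Pezzo surface of degree $1$ and Picard rank $1$. Over global function fields, the local-global principle for zero-cycles on rational surfaces is known away from the characteristic by work of Koll\'ar and Tian \cite{KT,Ti}; see also \cite{TX}. Those proofs use the geometry of a model over a finite field.

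Let $G$ be the group through which the Galois group of $k$ acts on $\Pic\ov X$, and $M/k$ the corresponding extension. On a del Pezzo surface of degree $1$ or $2$, the Bertini or Geiser involution induces an automorphism $\iota$ of $\Pic\ov X$ which is $-1$ on the orthogonal complement of the canonical class. We work under the following hypothesis.
\begin{itemize}
\item[$(*)$] $X$ is a del Pezzo surface of degree $1$ or $2$, and $\iota\in G$. If the degree is $2$, then $X(k)\neq\emptyset$, and no quadratic extension of $k$ is contained in the field of definition of each of the $28$ bitangents of the branch curve.
\end{itemize}
Such a surface has Picard rank $1$. In degree $1$, the hypothesis holds when $G$ is the whole Weyl group, and it holds for all but finitely many quadratic twists of any given surface. Let $k'$ be the fixed field of $\iota$ in $M$.

\begin{thm*}[\ref{main}]
Suppose $X$ satisfies $(*)$.
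\begin{enumerate}
\item $\Phi$ maps the kernel of $A_0(X)\to\bigoplus_v A_0(X_{k_v})$ isomorphically onto $\Sha^1(k,T)$.
\item Let $(z_v)\in\bigoplus_v A_0(X_{k_v})$ be orthogonal to $H^1(k,\Pic\ov X)$. Suppose $z_v=0$ for archimedean $v$, and $z_v$ is a norm from $\bigoplus_{w\mid v}A_0(X_{k'_w})$ for finite $v$. Then $(z_v)$ comes from $A_0(X)$.
\end{enumerate}
\end{thm*}

This falls short of the conjecture in general. We do not remove the assumption $\iota\in G$, and we do not treat local cycles which are not norms. In Theorem~\ref{twists} we check the local condition for an infinite family of quadratic twists of any $k$-rational del Pezzo surface of degree $1$, so that the whole sequence \eqref{A} is exact for these twists.

The paper is organized as follows. In section~\ref{twisted} we attach an invariant $\eta$ in degree $3$ Galois cohomology to classes of sheaves on $X$ twisted by an element $\alpha\in\Br(k)$. It vanishes when $\alpha=0$. In section~\ref{changing} we prove that $\alpha$ may be changed, without changing $\eta$, at any finite places where the class is locally zero (Theorem~\ref{transfer}). In section~\ref{applications} we write the obstruction to finding a zero-cycle as a sum of corestrictions of such invariants, and remove the twists in three steps. Section~\ref{example} gives surfaces over $\bQ$ for which the kernel in (1) is nonzero. The appendix contains a result on Severi--Brauer schemes over curves.

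\subsection{Definitions and notation}

Throughout, $k$ is a number field and $X$ is a smooth projective geometrically rational surface over $k$ with $X(k)\neq\emptyset$. A del Pezzo surface of degree $1$ always has a rational point. The letter $F$ denotes a field containing $k$, and $\cores$ denotes corestriction or direct image along a finite extension. The intersection form identifies $T$ with $\Pic\ov X\otimes\bG_m$. We set
\[\ov H^3(F)=H^3(F(X),\bQ/\bZ(2))/H^3(F,\bQ/\bZ(2)).\]

\begin{Prop}[\cite{Bl,CT83,Ka}]\label{bloch}
There is an exact sequence, compatible with restriction and corestriction,
\[0\to A_0(X_F)\xrightarrow{\Phi}H^1(F,T)\xrightarrow{\theta}\ov H^3(F).\]
\end{Prop}

We will need the construction of $\theta$. Let $\mathcal Z$ be the kernel of the divisor map on $\bigoplus_D\ov F(D)^*$, where $D$ runs over the integral curves on $X_{\ov F}$. The tame symbol gives Bloch's exact sequence
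\begin{equation}\label{k2}
0\to K_2\ov F(X)/K_2\ov F\to\mathcal Z\to\Pic\ov X\otimes\ov F^*\to0.
\end{equation}
The map $\theta$ is the boundary map to $H^2(F,K_2\ov F(X)/K_2\ov F)$, followed by Kahn's identification of this group with a subgroup of $\ov H^3(F)$. That identification comes from the Hochschild--Serre spectral sequence for $\bZ(2)$.

We call a finite place $v$ \emph{good} if $A_0(X_F)=0$ for every finite extension $F/k_v$. A place at which $X$ reduces to a smooth rational surface is good \cite[Theorem~A]{CT83}, so almost all places are good.

For a smooth projective variety $Y$ over a local field and $n\geq1$, the class in $\CH_0(Y)/n$ of an effective zero-cycle does not change when the cycle is moved slightly \cite[Lemme~1.8]{Wi}. We refer to this as \emph{local constancy}.

If $B$ is a smooth affine curve, we write $\ov B$ for its smooth completion and $\partial=\ov B\setminus B$ for the reduced boundary. The group $\Pic(\ov B,\partial)$ consists of the divisors on $B$ modulo the divisors of functions equal to $1$ on $\partial$. Its degree $0$ part is the group of rational points of a semiabelian variety, the generalized Jacobian.

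\section{Twisted sheaves and the invariant $\eta$}\label{twisted}

Let $\alpha\in\Br(F)$ be the class of a central simple algebra $A$. By an \emph{$A$-module} we mean a coherent sheaf of modules over $A\otimes\cO_{X_F}$. Let $K(F,\alpha)$ be the Grothendieck group of $A$-modules. By Morita equivalence it depends only on $\alpha$, and $K(F,0)=K_0(X_F)$. For a finite extension $F'/F$ we have $\cores:K(F',\alpha_{F'})\to K(F,\alpha)$. Define
\[K^0(F,\alpha)=\ker\big(K(F,\alpha)\to K_0(X_{\ov F})\big).\]
Let $Z(F,\alpha)$ be the subgroup of those elements of $K^0(F,\alpha)$ which are combinations of modules of finite length. Recall that a class in $K_0(X_{\ov F})$ is determined by its rank, first Chern class and Euler characteristic.

\begin{Lem}\label{basic}
\begin{enumerate}
\item $K^0(F,0)=Z(F,0)=A_0(X_F)$.
\item $K^0(F,\alpha)$ has finite exponent, and $K(F,\alpha)/K^0(F,\alpha)$ is torsion free.
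\item Let $Y$ be smooth, projective and geometrically connected, and let $\mathcal F$ be a coherent $A$-module on $X\times Y$. There is a homomorphism $\kappa:\CH_0(Y)\to K(F,\alpha)$, compatible with extension of $F$, such that $\kappa(y)=\cores_{F(y)/F}[\mathcal F_y]$ at closed points over which $\mathcal F$ is flat. It maps cycles of degree $0$ into $K^0(F,\alpha)$.
\item If $n$ kills $K^0(F,\alpha)$, then $\kappa$ takes the same value on cycles of equal degree which agree in $\CH_0(Y)/n$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (1) holds because $\Pic X_F$ injects into $\Pic X_{\ov F}$, and $\CH_0$ of a smooth surface injects into $K_0$. For (2), choose a finite extension $F'/F$ splitting both $\alpha$ and $T$. Then $K^0(F',\alpha_{F'})=0$ by (1) and Proposition~\ref{bloch}, so $[F':F]$ kills $K^0(F,\alpha)$. The quotient embeds in the free group $K_0(X_{\ov F})$.

In (3), $\kappa$ is the map $\CH_0(Y)\to K_0(Y)$ followed by the correspondence $[\mathcal F]$. The images of all geometric points have the same numerical invariants, which gives the assertion on degree $0$. Part (4) follows, since the difference of the two cycles is $n$ times a cycle of degree $0$.
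\end{proof}

If $Q$ is a torsion $A$-module, its \emph{divisor} is
\[\sum_D\frac{\operatorname{length}_{\cO_{X,D}}(Q_D)}{\deg A}\,D.\]
The coefficient of $D$ is a multiple of the index of $\alpha_{F(D)}$. By the localization sequence, this identifies the classes of rank $0$ in $K(F,\alpha)$, modulo those of finite length, with the group of all divisors having this divisibility property, modulo the divisors of reduced norms from $A_{F(X)}$.

If $e\in K^0(F,\alpha)$, its divisor is principal, say $\dv f$. We define
\[\eta(e)=\alpha\cup(f)\in\ov H^3(F).\]
This is well defined because the cup product of $\alpha$ with a reduced norm is zero. The map $\eta$ is additive and vanishes on $Z(F,\alpha)$. It commutes with corestriction by the projection formula.

\begin{Lem}\label{suslin}
Let $F$ be a nonarchimedean local field and let $\alpha$ have order $2$. If $e\in K^0(F,\alpha)$ and $\eta(e)=0$, then $e\in Z(F,\alpha)$.
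\end{Lem}

\begin{proof}
Since $H^3(F,\bQ/\bZ(2))=0$, we have $\alpha\cup(f)=0$. As $\alpha$ is the class of a quaternion algebra, $f$ is a reduced norm by \cite[Theorem~12.2]{MS}.
\end{proof}

\section{Changing the Brauer class}\label{changing}

\begin{thm}\label{transfer}
Suppose $k$ has a complex place. Let $\alpha,\alpha'\in\Br(k)$ agree at the real places, let $\Sigma$ be the set of places where they differ, and let $S\supset\Sigma$ be a finite set of finite places. Suppose $e\in K^0(k,\alpha)$ satisfies $e_v=0$ for all $v\in\Sigma$. Then there is $e'\in K^0(k,\alpha')$ with
\[\eta(e')=\eta(e),\qquad e'_v=0\ \text{ for } v\in\Sigma,\qquad e'_v=e_v\ \text{ for } v\in S\setminus\Sigma.\]
\end{thm}

We may assume $\Sigma\neq\emptyset$. The plan is to write $e$ as the difference of two members of a family of sheaves over a curve, along which the twisting algebra varies. We then move the corresponding divisor on the curve to points where the algebra has class $\alpha'$. The curve is supplied by the next two lemmas.

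\begin{Lem}\label{space}
There exist a smooth affine geometrically connected $k$-variety $U$ of dimension at least $2$, an Azumaya algebra $\cA$ on $U$, a $U$-flat coherent $\cA$-module $\cE$ on $X\times U$ with torsion free fibers, points $P_0,P_1\in U(k)$, and a function $t:U\to\bA^1$, with the following properties.
\begin{enumerate}
\item $\cA$ has class $\alpha$ at $P_0$ and $P_1$, and $e=[\cE_{P_0}]-[\cE_{P_1}]$.
\item For each $v\in\Sigma$, the map $t$ has a section $\lambda_v:\bA^1_{k_v}\to U_{k_v}$ with $\lambda_v(0)=P_0$ and $\lambda_v(1)=P_1$.
\end{enumerate}
\end{Lem}

\begin{Lem}\label{curve}
For every $n\geq1$ there is a smooth geometrically connected closed curve $B\subset U$ through $P_0$ and $P_1$ such that $P_0-P_1$ is divisible by $n$ in $\Pic(\ov B_{k_v},\partial)$ for all $v\in\Sigma$.
\end{Lem}

We first deduce the theorem, and then prove the lemmas.

\begin{proof}[Proof of Theorem~\ref{transfer}]
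Let $A'$ represent $\alpha'$, and let $\nu$ be the degree of $\cA\otimes A'^{\,\mathrm{op}}$. Choose $n'$ killing $K^0(k_v,\alpha')$ for all $v\in S$. Take $B$ as in Lemma~\ref{curve} with $n=\nu n'$. Let $\pi:Y\to B$ be the Severi--Brauer scheme of $\cA\otimes A'^{\,\mathrm{op}}$, with smooth projective completion $\ov Y$.

For $v\in\Sigma$ put $y_v=0$. For $v\notin\Sigma$ the points $P_0,P_1$ lift to $k_v$-points $\til P_0,\til P_1$ of $Y$, and we put $y_v=\til P_0-\til P_1$. Proposition~\ref{SB} gives a zero-cycle $y$ on $Y$ and a function $h$ equal to $1$ on $\partial$, with
\[\dv h=\pi_*y-P_0+P_1,\qquad y= y_v\text{ in }\CH_0(\ov Y_{k_v})/n'\ \text{ for }v\in S.\]
Over $Y$ the algebra $\cA$ is Morita equivalent to $A'$. So $\cE$ gives an $A'$-module on $X\times Y$, which we extend to $X\times\ov Y$. Let $\kappa$ be the resulting map of Lemma~\ref{basic}, and put $e'=\kappa(y)$. Since $y$ has degree $0$, we have $e'\in K^0(k,\alpha')$, and $e'_v=\kappa(y_v)$ for $v\in S$. This is $0$ for $v\in\Sigma$ and $e_v$ otherwise.

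It remains to compare $\eta(e)$ and $\eta(e')$. Let $R$ be the semilocal ring of $B$ at $P_0$, $P_1$ and the images of the points of $y$. Let $R'$ be the semilocal ring of $X\times B$ at the generic points of the corresponding fibers. Over a connected semilocal ring, the finitely generated projective modules over an Azumaya algebra are the multiples of a single one \cite{DM}. The derived restriction of $\cE$ to a rational point of $X$ shows that there is a projective $\cA_R$-module $W$ of the same rank as $\cE$. Hence there is an isomorphism $\varphi:W\otimes R'\to\cE\otimes R'$.

The divisor of $\det\varphi$ on $X\times\Spec R$ has no vertical components. It has the form $(\deg\cA)\Delta$, where the coefficient of each component of $\Delta$ is a multiple of the index of $\cA$ along that component. Since the Picard scheme of $X$ is \'etale and $R$ is semilocal, we may write
\[\Delta=\Delta_0\times\Spec R+\dv f,\]
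where $\Delta_0$ is the fiber of $\Delta$ at $P_0$ and $f\in R'^*$. For each closed point $b$ of $\Spec R$, the class $[\cE_b]-[W_b\otimes\cO_X]$ has divisor $\Delta_0+\dv f_b$. The contributions of $W$ and $\Delta_0$ cancel in a cycle of degree $0$. It follows that
\begin{equation}\label{difference}
\eta(e')-\eta(e)=\sum_b\ord_b(h)\cores_{k(b)/k}\big([\cA_b]\cup(f_b)\big).
\end{equation}

Now consider the class $[\cA]\cup(f)\cup(h)$ on the curve $\ov B_{k(X)}$. The sum of the corestrictions of its residues is zero. The residues are as follows.
\begin{itemize}
\item The closed points of $\Spec R$ contribute \eqref{difference}, up to a common sign.
\item At a point of $\partial$ the residue is zero, since $h$ is a principal unit and so is divisible in the multiplicative group of the completion.
\item At any other closed point $b$ of $B$, the residue is a multiple of $[\cA_b]\cup(h(b))$. Its corestriction is zero in $\ov H^3(k)$.
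\item The remaining points correspond to prime divisors of $X\times B$ dominating both factors. There $h$ is a unit, and the order of $f$ kills the class of $\cA$. So the residue is zero.
\end{itemize}
Thus \eqref{difference} vanishes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{space}]
Let $A$ represent $\alpha$, with degree $d$.

\emph{Step 1: affine lines of modules.} Since $X$ is smooth, $K(k,\alpha)$ is also the Grothendieck group of the $A$-modules which are locally free over $\cO_X$. Write $e=[E_0]-[E_1]$ with $E_i$ locally free. Let $v\in\Sigma$. As $e_v=0$, Heller's criterion \cite{He} gives locally free $A$-modules $C',C'',C_v$ over $k_v$ and exact sequences
\[0\to C'\to E_i\oplus C_v\to C''\to0,\qquad i=0,1.\]
These data are defined over a finitely generated $k$-subalgebra of $k_v$. Such an algebra has a $k$-homomorphism to the algebraic closure of $k$ in $k_v$. So we may assume that the data are defined over a number field inside $k_v$. The direct image of $C_v$ from that field to $k$ is a module which over $k_v$ has $C_v$ as a direct summand.

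Add these direct images, for all $v\in\Sigma$, to both $E_0$ and $E_1$. Add also enough copies of $A\otimes\cO_X$ to make the rank greater than $d^2$. Over each $k_v$ with $v\in\Sigma$, the modules $E_0$ and $E_1$ are now extensions of the same pair of modules. The line through the two extension classes gives a locally free $A$-module $\mathcal V_v$ on $X\times\bA^1_{k_v}$, with fibers $E_0$ and $E_1$ at $0$ and $1$.

\emph{Step 2: removing obstructions.} We make elementary modifications at points, as in \cite{Ar,dJ}. Under Morita equivalence, a geometric fiber of $\mathcal V_v$ is a vector bundle $V$ of rank $\rho>d$. Choose $a\geq1$ bounding $\dim\Hom(V,V\otimes\omega_X)$ for all these $V$. Since $H^0(\omega_X)=0$, a nonzero $u:V\to V\otimes\omega_X$ is scalar only on a proper closed subset. This subset lies on a curve of bounded degree. Hence there is a finite reduced $k$-subscheme $Z\subset X$ such that every such $u$ is nonscalar at $a+1$ or more geometric points of $Z$.

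A homomorphism $q$ from the fiber to $A\otimes\cO_Z$ is a family of linear maps $q_z$ from $V(z)$ to a space of dimension $d$, for $z\in Z(\ov k)$. Call $q$ \emph{bad} if it is not surjective, or if its kernel $E\subset V$ has $\Ext^2(E,E)\neq0$. This is a closed condition.

The first case has codimension at least $\rho-d+1\geq2$. In the second case, Serre duality gives a nonzero map $E\to E\otimes\omega_X$. It extends to a map $u:V\to V\otimes\omega_X$ preserving each $\ker q_z$. For fixed $u$, this is a nontrivial condition on $q_z$ for at least $a+1$ points $z$. As $u$ varies in a projective space of dimension at most $a-1$, this case also has codimension at least $2$.

Choose $q_i:E_i\to A\otimes\cO_Z$ over $k$ which are not bad. For each $v\in\Sigma$, trivialize the bundle of homomorphisms over $\bA^1_{k_v}$. For a general vector $q'$, the section $(1-t)q_0+tq_1+t(t-1)q'$ is nowhere bad. Replace $E_i$ and $\mathcal V_v$ by the kernels. This does not change $[E_0]-[E_1]$. The families $\mathcal V_v$ are flat, and their geometric fibers are torsion free with vanishing $\Ext^2$.

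\emph{Step 3: the parameter space.} The sheaves $E$ obtained from these fibers form a bounded family with a single Hilbert polynomial. Choose $m$ such that they are all $m$-regular, and put $l=h^0(E(m))$. In the Quot scheme of $\cO_X(-m)^l$, let $Q$ be the open set of torsion free $m$-regular quotients $E$ with this Hilbert polynomial, with $\Ext^2(E,E)=0$, and whose $l$ given sections form a basis of $H^0(E(m))$. If $I$ is the kernel of such a quotient, then $\Ext^1(I,E)=0$. So $Q$ is smooth \cite[\S2.2]{HL}.

Embed $\mathrm{PGL}_l$ in $\mathrm{SL}_{l^2}$ by its action on matrices, and set
\[U'=(Q\times\mathrm{SL}_{l^2})/\mathrm{PGL}_l.\]
This is a smooth quasi-projective variety. The matrix algebra descends to an Azumaya algebra $\cA$ on $U'$. The universal quotient, tensored with the dual of the standard representation, descends to an $\cA$-module $\cE$.

The modules $E_i$ and $\mathcal V_v$ define morphisms from $\Spec k$ and $\bA^1_{k_v}$ to the stack $[Q/\mathrm{PGL}_l]=[U'/\mathrm{SL}_{l^2}]$. They lift to $U'$ because $\mathrm{SL}_{l^2}$-torsors over these schemes are trivial. Since $\mathrm{SL}_{l^2}(k_v)$ is generated by elementary matrices, we can adjust the lifted lines to pass through the lifted points at $0$ and $1$. The component of $U'$ containing them has a $k$-point, so it is geometrically connected.

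By Jouanolou's trick, there is an affine variety $U''$ which is a torsor under a vector bundle over this component. The points and lines lift compatibly to $U''$. Take $U=U''\times\bA^1$, with $t$ the second projection and $\lambda_v$ the graph of the lifted line.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{curve}]
Put $r=\dim U-1$. The image of $\lambda_v$ is a closed affine line, so its conormal bundle is free. Choose an $r$-tuple $g_v$ of functions on $U_{k_v}$ vanishing on this line and generating the conormal bundle. Let $W$ be the space of functions on $U$ which vanish at $P_0$ and $P_1$ and have degree at most some large bound in an affine embedding. We may assume $g_v\in W^r\otimes k_v$. By Bertini's theorem, a general $g\in W^r$ cuts out a smooth geometrically connected curve $B_g$ through $P_0$ and $P_1$.

The map
\[\{(u,g)\in U\times W^r: g(u)=0\}\to\bA^1\times W^r,\qquad(u,g)\mapsto(t(u),g),\]
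has the section $\lambda_v$ over $\bA^1\times\{g_v\}$, and is \'etale along it. Fix a radius $\varrho>1$, and let $D_\varrho$ be the closed disc of that radius over $k_v$. By Hensel's lemma the section extends analytically over $D_\varrho\times\Omega_v$, for a small neighborhood $\Omega_v$ of $g_v$. By uniqueness, it takes the values $P_0$ and $P_1$ at $t=0$ and $t=1$.

Use weak approximation to choose a general $g\in W^r$ lying in every $\Omega_v$, and let $B=B_g$. Let $J$ be its generalized Jacobian. For $v\in\Sigma$ we have an analytic map $D_\varrho\to B\to J$ which sends $0$ to $0$ and $1$ to $P_1-P_0$. Pull back the covering $[n]:J\to J$ to $D_\varrho$.

Over a completed algebraic closure of $k_v$, this torsor is a product of $\mu_n$-torsors. Each is obtained by taking an $n$th root of a unit $1+\psi$, with $\psi(0)=0$ and $|\psi|<1$ on $D_\varrho$. On the unit disc we have $|\psi|\leq1/\varrho$. So $1+\psi$ is an $n$th power there once $\varrho$ exceeds a bound depending only on $n$ and $v$. We choose $\varrho$ in this way. The torsor is then geometrically trivial on the unit disc, so its fibers at $0$ and $1$ are isomorphic Galois sets. The first has a rational point. Therefore $P_1-P_0\in nJ(k_v)$.
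\end{proof}

\section{Applications}\label{applications}

\subsection{Central involutions}

Let $\iota$ be any central element of order $2$ in $G$, and let $k'$ be its fixed field in $M$. Put
\[N=\{n\in\Pic\ov X:\iota n=-n\},\qquad T_N=N\otimes\bG_m.\]
We write $\theta$ also for the composite $H^1(F,T_N)\to H^1(F,T)\to\ov H^3(F)$. We call a class in $H^1(F,T_N)$ \emph{algebraic} if it is killed by $\theta$. By Proposition~\ref{bloch}, this means that its image in $H^1(F,T)$ comes from a zero-cycle.

\begin{thm}\label{involution}
Let $\xi\in H^1(k,T_N)$ be zero at the archimedean places. Suppose that for every finite place $v$ we have $\xi_v=\sum_{w\mid v}\cores(x_w)$, with $x_w\in H^1(k'_w,T_N)$ algebraic. Then $\xi$ is algebraic.
\end{thm}

The proof uses three lemmas. The first expresses $\theta$ through twisted sheaves. Let $F\supset k'$ be a field such that $M_F=M\otimes_{k'}F$ is a field. Then
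\[H^1(F,T_N)=(N/2N)\otimes\Br(M_F/F).\]
We have $K_0(X_M)=K_0(\ov X)$, because $X$ has a rational point and $A_0(X_M)=0$. For $n\in N$, let $[n]\in K_0(X_M)$ be the class with rank $0$, first Chern class $n$ and Euler characteristic $0$. The map $n\mapsto[n]$ is additive and $G$-equivariant. For $\beta\in\Br(M_F/F)$ define
\[j_\beta(n)=\cores_{M_F/F}[n]\in K(F,\beta).\]
Its geometric class is $[n]+[\iota n]=0$, so it lies in $K^0(F,\beta)$. Also $j_\beta(n)=j_\beta(\iota n)=-j_\beta(n)$, so $j_\beta$ factors through $N/2N$.

Choose a divisor $D$ on $X_M$ of class $n$, and $f_n\in k'(X)^*$ with divisor $D+\iota D$.

\begin{Lem}\label{symbol}
We have $\theta(n\otimes\beta)=\beta\cup(f_n)=\eta(j_\beta(n))$.
\end{Lem}

\begin{proof}
The second equality is the definition of $\eta$. Write $\beta=\chi\cup(a)$, with $\chi$ the character of $M_F/F$. The class $n\otimes\beta$ is given by the cocycle taking $\iota$ to $n\otimes a$. In \eqref{k2} this lifts to the constant function $a$ on $D$. The norm of the lift is the function $a$ on $\dv f_n$, which is the tame symbol of $\pm\{f_n,a\}$. So the boundary is the cup product of $\{f_n,a\}$ with the class of $\chi$ in $H^2(F,\bZ)$. Its image in $\ov H^3(F)$ is $\chi\cup(a)\cup(f_n)$. Signs do not matter, as these classes are killed by $2$.
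\end{proof}

\begin{Lem}\label{tate}
Under the hypotheses of Theorem~\ref{involution}, there are a finite set $\Sigma$ of places of $k$ and a class $\xi'\in H^1(k',T_N)$ with $\cores\xi'=\xi$, such that:
\begin{enumerate}
\item $\Sigma$ has even cardinality, and each $v\in\Sigma$ is good, has decomposition group $\langle\iota\rangle$ in $G$, and satisfies $\xi_v=0$;
\item $\xi'_w$ is zero for archimedean $w$, and algebraic for every $w$ not above $\Sigma$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal Y$ be the free abelian group on the places of $M$, and $\mathcal X$ its subgroup of degree $0$. For $H\subset G$, Tate's theorem \cite{Ta} identifies $H^1(M^H,T_N)$ with the torsion subgroup of the coinvariants $(N\otimes\mathcal X)_H$. Corestriction corresponds to the natural projection, and localization corresponds to the map to $(N\otimes\mathcal Y)_H$.

We may take $x_w=0$ whenever $\xi_v=0$. Represent the family $(x_w)$ by $x\in N\otimes\mathcal Y$, supported on finite places fixed by $\iota$. Represent $\xi$ by $\til\xi\in N\otimes\mathcal X$. These agree in $(N\otimes\mathcal Y)_G$, so
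\[\til\xi-x=\sum_i(g_i-1)(n_i\otimes p_i)\]
for some $g_i\in G$, $n_i\in N$ and places $p_i$. By the Chebotarev theorem, choose places $q_i$ of $M$ with decomposition group $\langle\iota\rangle$, lying over good places of $k$ at which $\xi$ vanishes. Let $\Sigma$ consist of these places of $k$, together with one more such place if parity requires it. Put
\[x'=x+\sum_i(g_i-1)(n_i\otimes q_i)=\til\xi-\sum_i(g_i-1)\big(n_i\otimes(p_i-q_i)\big).\]
Then $x'$ lies in $N\otimes\mathcal X$ and represents $\xi$. Since $\iota$ is central, $x'$ is supported on places fixed by $\iota$, so $(1+\iota)x'=0$. Thus $x'$ defines the required class $\xi'$.
\end{proof}

\begin{Lem}\label{lift}
Let $W$ be a finite set of finite places of $k'$. Let $\beta_i\in\Br(k')$ be finitely many quaternion classes, ramified exactly on subsets $W_i\subset W$. Let $z_{i,w}\in Z(k'_w,\beta_i)$ be given for $w\in W$.

Then there is a finite extension $L/k'$, with a place $\til w$ above each $w\in W$ such that $L_{\til w}=k'_w$, having the following property. If $\til\beta_i\in\Br(L)$ is the quaternion class ramified exactly on $\til W_i=\{\til w:w\in W_i\}$, then there is $z_i\in Z(L,\til\beta_i)$ with localization $z_{i,w}$ at $\til w$ for all $w\in W$.
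\end{Lem}

\begin{proof}
Let $Y_i$ be the product of $X_{k'}$ with the conic of $\beta_i$. There is a map $\kappa$ as in Lemma~\ref{basic} which sends a closed point $y$ of $Y_i$, lying over $x\in X$, to the corestriction from the residue field of $y$ of $[\cO_x]$. Every simple module of finite length arises from a cycle in this way, by splitting a division algebra with a maximal subfield.

So $z_{i,w}=\kappa(c^+_{i,w}-c^-_{i,w})$ for effective cycles of equal degree. After adding the same cycle to both, we may assume that this degree $m_i$ does not depend on $w$. By local constancy and Lemma~\ref{basic}(4), we may move the cycles slightly. In particular we may assume them reduced.

They then define a $k'_w$-point of $H=\prod_iH_i\times H_i$, where $H_i$ is the smooth geometrically integral variety of reduced zero-cycles of degree $m_i$ on $Y_i$. Choose an \'etale map from a dense open subset of $H$ to affine space, and move the local points into this subset. By Hilbert's irreducibility theorem, there is a $k'$-point of affine space close to all their images whose fiber is the spectrum of a field $L$. This gives the places $\til w$, and cycles $c_i^\pm$ over $L$ which are close to $c^\pm_{i,w}$ at $\til w$.

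The residue fields of the points of $c_i^\pm$ split $\beta_i$. They therefore split $\til\beta_i$ everywhere locally, and hence globally. The formula for $\kappa(c_i^+-c_i^-)$ thus defines a class $z_i\in Z(L,\til\beta_i)$, which has the required localizations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{involution}]
Lemma~\ref{tate} shows that $2\xi=0$. The hypotheses are preserved by a cubic extension of $k$ linearly disjoint from $M$, and the conclusion descends by corestriction. So we may assume that $k$ has a complex place.

Take $\Sigma$ and $\xi'$ from Lemma~\ref{tate}. With respect to a basis $(n_i)$ of $N$, write
\[\xi'=\sum_i n_i\otimes\beta_i,\qquad\beta_i\in\Br(M/k').\]
Let $W_i$ be the ramification set of $\beta_i$. Choose a finite set $W$ of finite places of $k'$, none of them split in $M$, which has even cardinality and contains all the $W_i$ and all places above $\Sigma$. Write $W=W_\Sigma\sqcup W'$, where $W_\Sigma$ is the set of places above $\Sigma$. Let $\beta\in\Br(M/k')$ be ramified exactly on $W$.

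For $w\in W$, the rule $n\otimes\beta_w\mapsto j_{\beta_w}(n)$ defines a homomorphism
\[j:H^1(k'_w,T_N)\to K^0(k'_w,\beta_w),\]
and $\eta\circ j=\theta$ by Lemma~\ref{symbol}. For $w\in W'$ the class $\xi'_w$ is algebraic, so $j(\xi'_w)\in Z(k'_w,\beta_w)$ by Lemma~\ref{suslin}. Apply Lemma~\ref{lift} to the classes $\beta_i$ and $\beta$, with local data
\[z_{i,w}=\begin{cases}0&w\in W_i,\\ j_0(n_i)&w\in W\setminus W_i,\end{cases}\qquad
z_w=\begin{cases}0&w\in W_\Sigma,\\ j(\xi'_w)&w\in W'.\end{cases}\]
We obtain a field $L$, classes $\til\beta_i,\til\beta\in\Br(L)$ split by $ML$, and elements $z_i\in Z(L,\til\beta_i)$ and $z\in Z(L,\til\beta)$. We now change the Brauer class three times.

\emph{From $\til\beta_i$ to $\til\beta$.} The class $e_i=j_{\til\beta_i}(n_i)-z_i$ is zero on $\til W\setminus\til W_i$, which is the set where $\til\beta_i$ and $\til\beta$ differ. Theorem~\ref{transfer}, with $S=\til W$, gives $e_i'\in K^0(L,\til\beta)$. Put $e=\sum_ie'_i-z$. Then $e_{\til w}=0$ for $w\in W'$, and $e_{\til w}=j(\xi'_w)$ for $w\in W_\Sigma$. Since $\cores_{L/k'}\til\beta_i=\beta_i$, we have
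\[\cores_{L/k'}\eta(e)=\sum_i\beta_i\cup(f_{n_i})=\theta(\xi').\]

\emph{From $\til\beta$ to a class defined over $k$.} Let $\alpha\in\Br(k)$ be the quaternion class ramified exactly on $\Sigma$. The places of $\Sigma$ split completely in $k'$, so $\alpha_L$ and $\til\beta$ agree on $\til W_\Sigma$. At every other place of $L$ above $\Sigma$, the class $\til\beta$ is split. There $e$ is zero by Lemma~\ref{basic}(1), because the places of $\Sigma$ are good. Thus $e$ is zero wherever $\alpha_L$ and $\til\beta$ differ.

Apply Theorem~\ref{transfer}, with $S$ consisting of $\til W'$ and all places above $\Sigma$. We get $e'\in K^0(L,\alpha_L)$. Put $e''=\cores_{L/k}e'\in K^0(k,\alpha)$. Then $\eta(e'')=\cores_{k'/k}\theta(\xi')=\theta(\xi)$.

\emph{From $\alpha$ to $0$.} Let $v\in\Sigma$. For each $w\mid v$ we have $k'_w=k_v$, and the map $j$ depends only on the surface $X_{k_v}$. Hence
\[e''_v=\sum_{w\mid v}j(\xi'_w)=j(\xi_v)=0.\]
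Theorem~\ref{transfer} gives a class in $K^0(k,0)$ with the same invariant as $e''$. That invariant is zero, so $\theta(\xi)=0$.
\end{proof}

\subsection{Del Pezzo surfaces}

\begin{thm}\label{main}
Suppose $X$ satisfies $(*)$.
\begin{enumerate}
\item $\Phi$ maps the kernel of $A_0(X)\to\bigoplus_v A_0(X_{k_v})$ isomorphically onto $\Sha^1(k,T)$.
\item Let $(z_v)\in\bigoplus_v A_0(X_{k_v})$ be orthogonal to $H^1(k,\Pic\ov X)$. Suppose $z_v=0$ for archimedean $v$, and $z_v$ is a norm from $\bigoplus_{w\mid v}A_0(X_{k'_w})$ for finite $v$. Then $(z_v)$ comes from $A_0(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
Given $(z_v)$ as in (2), the Poitou--Tate sequence provides $\xi\in H^1(k,T)$ with $\xi_v=\Phi(z_v)$ for all $v$. We show that every such $\xi$ lies in $\Phi(A_0(X))$. As $\Phi$ is injective over all fields, this gives (2), and the case $z_v=0$ gives (1).

The involution $\iota$ is central in the Weyl group. Intersection with the anticanonical class gives an exact sequence
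\begin{equation}\label{degree}
0\to N\to\Pic\ov X\to\bZ\to0.
\end{equation}
In degree $1$ it splits. Then $H^1(F,T_N)=H^1(F,T)$ for all $F$, and Theorem~\ref{involution} applies directly.

In degree $2$ we get exact sequences
\[F^*\xrightarrow{\delta}H^1(F,T_N)\to H^1(F,T)\to0.\]
Lift $\xi$ to $\til\xi\in H^1(k,T_N)$. There are algebraic classes $x_w$, zero at archimedean places, and an id\`ele $(a_v)$ such that
\[\til\xi_v=\sum_{w\mid v}\cores(x_w)+\delta(a_v).\]
Let $I$ be the group of id\`eles $(b_v)$ such that $b_v\in\ker\delta$ for archimedean $v$, and $b_v$ is the product of an element of $\ker\delta$ and a norm from $k'\otimes k_v$ for finite $v$. Classes in the image of $\delta$ are algebraic. So if $(a_v)\in aI$ for some $a\in k^*$, then Theorem~\ref{involution} applies to $\til\xi-\delta(a)$. It therefore suffices to show that $k^*I$ is the whole id\`ele group.

The group $I$ contains all squares, since the anticanonical class has degree $2$. It contains the norms of finite id\`eles of $k'$. For each exceptional curve $\ell$, the sequence \eqref{degree} splits over the field of definition $k(\ell)$. So $I$ contains the norms of id\`eles of $k(\ell)$, and in particular $I$ is open. By class field theory, a nontrivial character vanishing on $k^*I$ would define a quadratic extension contained in $k'\cap k(\ell)$ for all $\ell$. But $k'\cap k(\ell)$ is the field of definition of the bitangent under $\ell$, so this is excluded by $(*)$.
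\end{proof}

\subsection{Quadratic twists}

Let $X_1$ be a del Pezzo surface of degree $1$, given in $\bP(1,1,2,3)$ by $y^2=x^3+A(s,t)x+B(s,t)$. For $d\in k^*$, let $X_d$ be the surface
\[dy^2=x^3+A(s,t)x+B(s,t).\]
Let $S_0$ be a finite set of places containing the archimedean places, the places above $2$ and $3$, and the places where the equation of $X_1$ has bad reduction.

\begin{thm}\label{twists}
Suppose $A_0((X_1)_{k_v})=0$ for all $v\in S_0$, as happens if $X_1$ is $k$-rational. Let $d\in k^*$ be a square at every place of $S_0$, and have odd valuation at some finite place. Then $X_d$ has Picard rank $1$, and the sequence \eqref{A} is exact for $X_d$.
\end{thm}

\begin{proof}
Put $X=X_d$. The Galois action on $N$ is the one for $X_1$, multiplied by the quadratic character of $d$. Where $d$ has odd valuation, inertia therefore acts through $\langle\iota\rangle$. So $(*)$ holds.

We have $A_0(X_{k_v})=0$ for $v\in S_0$ by hypothesis. The same holds at the other places where $d$ has even valuation, by good reduction. By Theorem~\ref{main}, it remains to show that $A_0(X_{k_v})$ consists of norms when $d$ has odd valuation at $v$.

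Let $F=k'_w$ with $w\mid v$. This is an unramified extension of $k_v$, and $M_F=F(\sqrt d)$. By local Tate--Nakayama duality, the corestriction $H^1(F,T)\to H^1(k_v,T)$ is the projection of $N/2N$ onto its coinvariants under the decomposition group. So it is surjective, and it suffices to show that $\Phi:A_0(X_F)\to H^1(F,T)$ is surjective.

The dual of $H^1(F,T)$ is $\Br(X_F)/\Br(F)=N/2N$, where $n$ corresponds to the quaternion algebra $(d,f_n)$. This duality is compatible with evaluation on zero-cycles \cite{CTS}. So for $n\notin2N$ we must find a cycle of degree $0$ on which $(d,f_n)$ is nonzero.

Let $C\subset X_F$ be the genus $4$ curve $y=0$, and $J$ its Jacobian. Restriction of divisors gives an isomorphism $N/2N\cong J[2]$ \cite{Za}. Represent $n$ by a combination $D$ of exceptional curves and anticanonical curves defined over $F$. The Galois conjugate of $D$ is then its image under the Bertini involution, which fixes $C$ pointwise. So $f_n|_C$ has divisor $2D|_C$.

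Evaluation of $f_n$ on divisors of degree $0$ on $C$ is therefore the composite
\[J(F)\to H^1(F,J[2])\to H^1(F,\mu_2)=F^*/F^{*2},\]
where the second map is the Weil pairing with the nonzero point $D|_C$. Now $J$ has good reduction, the residue characteristic is odd, and $J[2]$ is constant. So the first map has image the unramified classes, and the composite takes some nonsquare unit $u$ as a value. Since $d$ has odd valuation, $(d,u)\neq0$.
\end{proof}

For example, if $X_1$ is the blowup of $\bP^2$ at a general closed point of degree $8$, then these surfaces $X_d$ have Galois group $S_8\times\bZ/2$.

\section{An example}\label{example}

\begin{Ex}
There is a del Pezzo surface $X$ of degree $1$ and Picard rank $1$ over $\bQ$, split by $M=\bQ(\sqrt{13},\sqrt{17},\sqrt{53})$, such that the kernel of $A_0(X)\to\bigoplus_vA_0(X_{\bQ_v})$ has at least four elements.
\end{Ex}

\begin{proof}
Let $H$ be the extended Hamming code, that is, the space of affine functions on $\mathbb F_2^3$. We identify a function with its support. Given orthogonal roots $r_x$ for $x\in\mathbb F_2^3$, the lattice $N=E_8$ consists of the vectors $\frac12\sum a_xr_x$ with $a_x\in\bZ$ and $(a_x\bmod2)\in H$.

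For $I\subset\mathbb F_2^3$, let $s_I$ be the product of the reflections in the $r_x$ with $x\in I$, and let $r_I$ be the class of $\sum_{x\in I}r_x$ in $N/2N$. Then $r_I=0$ exactly when $I\in H$. If $n\in N$ corresponds to $h\in H$, then $(s_I-1)n=r_{I\cap h}$ in $N/2N$.

Let $\Omega$ be the union of the pairs $\{000,001\}$, $\{010,100\}$ and $\{011,111\}$. Let $I_1,I_2,I_3$ be the unions of two of these pairs. Each $I_i$ is affinely independent. Put $\Gamma=\{1,s_{I_1},s_{I_2},s_{I_3}\}$.

For $u\subset\Omega$, the map $c_u(s_I)=r_{I\cap u}$ is a cocycle of $\Gamma$ with values in $N/2N$. Affine functions take arbitrary values on $I_i$, so $c_u$ is a coboundary on each cyclic subgroup. No nonempty subset of $I_i$ lies in $H$, so $c_u$ is a coboundary on $\Gamma$ only if $u=h\cap\Omega$ for some $h\in H$. There are $64$ subsets $u$ and $16$ elements of $H$. We obtain at least four classes in $H^1(\Gamma,N/2N)$ which vanish on all cyclic subgroups.

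Let $G=\Gamma\times\langle\iota\rangle$. The Hochschild--Serre spectral sequence gives $H^2(G,N)=H^1(\Gamma,N/2N)$, compatibly with restriction to subgroups containing $\iota$. So at least four classes in $H^2(G,N)$ vanish on all cyclic subgroups of $G$.

The primes $13$, $17$ and $53$ are congruent to $1$ modulo $4$ and are squares modulo one another. Hence all decomposition groups of $M/\bQ$ are cyclic. Identify the Galois group of $M/\bQ$ with $G$. This action on $N$ is realized by a del Pezzo surface $X$ of degree $1$: take Shioda's family \cite{Sh}, whose coefficients are the invariants of $W(E_8)$, at a general rational point of the corresponding twist of the reflection representation. By Poitou--Tate duality, $\Sha^1(\bQ,T)$ has at least four elements. The result follows from Theorem~\ref{main}(1).
\end{proof}

\appendix

\section{Severi--Brauer schemes over curves}

The following is a form of Salberger's approximation argument \cite{Sa}, as adapted to curves of higher genus in \cite{CT00,Wi}. Because the divisor class on the base is assumed to be global, no hypothesis on Tate--Shafarevich groups is needed.

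\begin{Prop}\label{SB}
Suppose $k$ has a complex place $v_0$. Let $B$ be a smooth affine geometrically connected curve over $k$. Let $\pi:Y\to B$ be the Severi--Brauer scheme of an Azumaya algebra of degree $\nu$, with smooth projective completion $\ov Y$. Let $n=\nu n'$, let $z$ be a divisor on $B$, and let $S$ be a finite set of places.

Suppose that for each place $v$ we are given a zero-cycle $y_v$ on $Y_{k_v}$ with $\pi_*y_v=z$ in $\Pic(\ov B_{k_v},\partial)/n$. Then there is a zero-cycle $y$ on $Y$ with $\pi_*y=z$ in $\Pic(\ov B,\partial)$, and with $y=y_v$ in $\CH_0(\ov Y_{k_v})/n'$ for all finite $v\in S$.
\end{Prop}

\begin{proof}
Over any field, $\nu$ times an effective divisor on $B$ is the image of an effective cycle on $Y$. After adding a global cycle to all the $y_v$, and its image to $z$, we may assume that $z$ is effective.

Call an effective zero-cycle on $Y$ \emph{simple} if its direct image on $B$ is reduced. There are simple cycles over $k$ of arbitrarily large degree. Indeed, take an integral curve in $Y$ dominating $B$, and a nonconstant function generating its function field over $k(B)$. Almost all fibers of this function over points of $k$ are simple, and we can add fibers with disjoint images. Fix a simple cycle $c$ such that $D=\pi_*c$ has degree greater than $2g+\deg\partial$, where $g$ is the genus of $\ov B$.

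Enlarge $S$ to contain the archimedean places and at least one finite place. Enlarge it further so that $\ov B$, $\partial$ and the Azumaya algebra on $B$ spread out over the ring of $S$-integers, with the closure of $z+D$ disjoint from that of $\partial$.

\emph{Local cycles.} We claim that for large $m$, and each $v\in S\setminus\{v_0\}$, there is a simple cycle $y'_v$ with
\[\pi_*y'_v=z+(nm+1)D\ \text{ in }\Pic(\ov B_{k_v},\partial),\qquad y'_v=y_v+c\ \text{ in }\CH_0(\ov Y_{k_v})/n'.\]
Adding $n$ times a cycle, we may assume that $y_v$ is effective. Write $z-\pi_*y_v=nw$ in $\Pic(\ov B_{k_v},\partial)$. By Riemann--Roch, $w+mD$ is the class of an effective divisor on $B$ for large $m$. Thus $n(w+mD)=\pi_*(n'w')$ with $w'$ effective. Put $y''=y_v+n'w'$. The cycle $y''+c$ satisfies both equations, and we must deform it to a simple one.

Let $H''$ be the product of the Weil restrictions of $Y$ indexed by the points of $y''$, counted with multiplicity. Define $H$ in the same way from $c$. Since $H^1(\ov B,\cO(D-\partial))=0$, the map from $H$ to the Picard scheme of $(\ov B,\partial)$ is smooth at $c$. So the fiber of $H''\times H$ over the class of $\pi_*(y''+c)$ is smooth over $H''$ at the point $(y'',c)$.

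In this fiber the points of $y''$ move freely. For each position of these points, the remaining divisor moves without base points on $B$, since $\deg(D-\partial)\geq2g$. So the general point of the component through $(y'',c)$ is a simple cycle. A nearby $k_v$-point gives $y'_v$, by local constancy.

\emph{A global cycle.} Let $\mathcal L=\cO(z+(nm+1)D)$, with canonical section $s_0$. Each $\pi_*y'_v$ is the divisor of a section $s_v\in s_0+H^0(\mathcal L(-\partial))\otimes k_v$. By strong approximation away from $v_0$, there is a section $s$ over $k$, close to $s_v$ for all $v\in S\setminus\{v_0\}$, such that $s-s_0$ is an $S$-integral section of $\mathcal L(-\partial)$. Let $b=\dv s$, a reduced divisor on $B$.

For $v\in S\setminus\{v_0\}$, the divisor $b$ is the image of a simple cycle close to $y'_v$, because $\pi$ is smooth. For $v\notin S$, the section $s$ does not vanish on the reduction of $\partial$. So the points of $b$ over $k_v$ are integral points of $B$, and the algebra splits at them. At $v_0$ it splits trivially.

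By the Albert--Brauer--Hasse--Noether theorem, the algebra splits at every point of $b$. Hence $b=\pi_*y'$ for a simple cycle $y'$ over $k$. The fibers over $b$ are projective spaces, so any two simple lifts of $b$ are rationally equivalent. By local constancy, $y'=y'_v$ in $\CH_0(\ov Y_{k_v})/n'$ for $v\in S\setminus\{v_0\}$. Then $y=y'-(nm+1)c$ has the required properties.
\end{proof}

\end{document}
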